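\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{proof}{{\bf Proof.}}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tO}{\tilde O}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\bud}{\mathrm{bud}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\bm}{\bar\mu}

\title{A PTAS for Capacitated Vehicle Routing in Euclidean Spaces\\ of Dimension up to Seven}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the Capacitated Vehicle Routing Problem (CVRP) we must serve $n$ clients by tours from a depot, each serving at most $k$ clients, at minimum total length. For arbitrary $k$, a polynomial time approximation scheme (PTAS) was found only recently for the Euclidean plane, and the published schemes for higher dimensions take quasi-polynomial time. We give a randomized PTAS in $\RR^d$ for every $d\le 7$ and arbitrary $k$. For any fixed $d$ and $\delta>0$ our scheme runs in time $n^{O(1)}\exp((\log n)^{d/8+\delta})$. The algorithm rounds a linear program from large scales to small ones, using boxes whose shapes follow the effective electrical conductance of the fractional solution. In directions that conduct well, the errors made at different scales cancel.
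\end{abstract}

\section{Introduction}
The Capacitated Vehicle Routing Problem (CVRP) goes back to Dantzig and Ramser \cite{DR}. In its Euclidean unit demand version we are given $n$ clients and a depot in $\RR^d$, and a capacity $k$. We want a shortest collection of tours through the depot that serves every client, with at most $k$ clients per tour. Clients may coincide, so this includes splittable demands of polynomial total size.

For $k=n$ this is the Traveling Salesman Problem (TSP), which has a PTAS in every fixed dimension \cite{Arora}. For general $k$, Das and Mathieu \cite{DM} gave a quasi-polynomial time scheme (QPTAS) in the plane. Jayaprakash and Salavatipour \cite{JS} gave one for all doubling metrics and asked for polynomial time. Recent work \cite{Sitters,FGMRS} has settled the plane. To our knowledge, no PTAS for arbitrary capacity has been published beyond it.

\medskip\noindent\textbf{Question.} Does CVRP with arbitrary capacity have a PTAS in higher dimensions?\medskip

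We show that it does up to dimension seven.

\begin{theorem}\label{thm:main}
For any $d\le 7$ and $\eps>0$, there is a randomized polynomial time algorithm that, for any instance of unit demand CVRP in $\RR^d$, outputs a $(1+\eps)$-approximate solution with probability at least $1/2$.
\end{theorem}

This is the case $d\le 7$, $\delta<1/8$ of the following bound.

\begin{theorem}\label{thm:all}
For any fixed $d$ and $\eps,\delta>0$, such a solution can be found in time $n^{O(1)}\exp((\log n)^{d/8+\delta})$.
\end{theorem}

The exponent of $n$ depends on $d$ and $\eps$. We do not obtain a PTAS for $d\ge 8$.

\subsection{Related Works}
In general metrics, iterated tour partitioning \cite{HK,AG} has ratio one more than the ratio for TSP. Blauth, Traub and Vygen \cite{BTV} improved this slightly. Trees have a QPTAS \cite{JS} and a PTAS \cite{MZ}, and minor-free metrics have a QPTAS \cite{CLPP}.

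In the plane, a PTAS was known for restricted capacities \cite{HK,AKTT}, up to $k\le 2^{(\log n)^{f(\eps)}}$ \cite{ACL}. For arbitrary $k$, Sitters \cite{Sitters} achieved time $n^{O(\log\log n)}$, and Friggstad, Grandoni, Mousavi, Ren and Salavatipour \cite{FGMRS} gave a PTAS.\footnote{We have seen only excerpts of \cite{FGMRS} and use nothing from it. We understand ``Euclidean CVRP'' there to mean the plane, as it does in \cite{GMZ}.} In $\RR^d$, there is a PTAS for very small capacities \cite{KD}, and the scheme of \cite{JS} takes time $n^{(\log n)^{O(d)}}$.

Several of our ingredients have precedents. Replacing capacities by total loads for constantly many types of paths is due to Sitters \cite{Sitters}; we prove the variant we need. Section~\ref{sec:few} uses Arora's dissection \cite{Arora} with adaptively placed portals, in the spirit of \cite{KR,KNW}. Our linear program is of Sherali--Adams type \cite{SA}. Coarse-grained conductance matrices, their subadditivity, and Poincar\'e inequalities on boxes adapted to them come from homogenization theory, in particular the work of Armstrong and Kuusi \cite{AK}. We need versions for arbitrary weighted graphs and prove them here. We also use region growing \cite{LR} and quadtree spanners \cite{CK}.

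\subsection{Overview of our technique}
Let $L\approx\log n$. Once capacities are removed, we must route constantly many commodities through the clients. Many paths may cross each cell of a dissection. There are about $L$ levels, so the usual analysis needs $L^{d-1}$ portals per cell, each with a flow value. In polynomial time we can afford fewer than $L$ values.

We instead round a linear program from the top level down. The conditional expectation of the flow is a martingale. Hence a typical level changes the flow by a relative amount of only about $1/\sqrt L$, and only this change has to be matched across a cut.

The mismatches of different levels have mean zero. If they are repaired along the same edges, then their squares add up, and a coarse matching suffices. Such a repair is possible in the directions in which the edges used by the linear program conduct well. In the other directions we must match at resolution $1/\sqrt L$, but little flow moves in those directions.

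Suppose $r$ directions conduct, and stretch the cells by a factor $a$ along them. The long faces then need about $a^r$ values, and the end faces about $(\sqrt L/a)^{d-r}$. Balancing gives $L^{r(d-r)/(2d)}\le L^{d/8}$, which is less than $L$ for $d\le 7$. The main work is to show that an arbitrary weighted graph behaves in this way at most scales.

Section~\ref{sec:few} treats instances with few paths. Section~\ref{sec:circ} carries out the rounding for an abstract flow problem. Section~\ref{sec:cvrp} combines the two.

\section{Preliminaries}
We assume that $d\ge 2$ and that $n$ is large. Let $L$ be $\log n$ rounded up to a power of two. We write $X\lesssim Y$ for $X=O(Y)$, and $\tO(X)$ for $X\cdot(\log L)^{O(1)}$. Lengths and other real numbers are computed to polynomially many bits, which all our estimates tolerate. We use three known facts.
\begin{itemize}
\item \emph{Tour partitioning} \cite{HK,AG}. A tour of length $\tau$ through the depot and some clients can be turned into a solution for those clients of cost at most $\tau+\frac2k\sum_x \mathrm{dist}(x,\text{depot})$. The second term is a lower bound on their optimum.
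\item Any $m$ points in a bounded cube have a tour of length $O(m^{1-1/d})$ \cite{Few}.
\item \emph{Bounded distances} (\cite[Lemma 1]{Sitters}; see also \cite{ACL}). The clients can be randomly partitioned so that distances to the depot within a part differ by a factor of at most $e^{2/\eps}$, and the optima of the parts sum to at most $(1+\eps)\opt$ in expectation.
\end{itemize}
So we may assume that all distances to the depot lie between a positive constant and $1$. At negligible cost we move all points to a dyadic lattice of spacing $n^{-O(1)}$.

\begin{definition}
In a \textbf{routing instance} there are clients and $C$ colors. Each color has a set of allowed clients, a load bound, and terminals with integer supplies summing to zero. A \textbf{routing} assigns each client to a color for which it is allowed, within the load bounds. It also gives, for each color, a directed multigraph on points of $\RR^d$ that contains its clients. Out-degree minus in-degree must equal the supply at terminals and zero elsewhere, and each component must contain a terminal of that color. The cost is the total length.
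\end{definition}

\section{PTAS for Routing with Few Paths}\label{sec:few}
\begin{theorem}\label{thm:few}
Suppose $C=O(1)$, all points are integer points in a cube of side $n^{O(1)}$, and the absolute supplies sum to $S\le L^{O(1)}$. Then a $(1+\eps)$-approximate routing can be found in time $n^{O(1)}$ with high probability.
\end{theorem}

\subsection{Structure Theorem}
Fix an optimal routing. By shortcutting, it has $O(n+S)$ edges, all between integer points. Take a randomly shifted dissection down to unit cells, with cutting hyperplanes at half-integers. The routing crosses these hyperplanes $O(\opt)$ times; ties are broken by a fixed small perturbation.

A \emph{wall} of level $j$ is the common facet of two sibling cells of side $2^j$. Each crossing lies in one wall. That wall has level $j$ with probability at most $2^{-j}$, and the level depends only on the shift in the normal coordinate. A wall carries a grid of candidate portals with spacing $2^j/L^2$.

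Let $N_0=C(S+2)L^{2d+2}$, and let $K=\Theta(\eps^{-1}\log N_0)$ be a power of two. A wall is treated in one of two ways.
\begin{itemize}
\item A \emph{sparse} wall has at most $K^{d-1}$ chosen portals as its nodes, each of degree at most $2N_0$.
\item In a \emph{wired} wall, a spanning tree of all candidates, of length at most $2^jL^{2d}$, is contracted to one node. Its price is $C(S+2)$ times the length of the tree.
\end{itemize}
A routing in the contracted space is \emph{structured} if each edge belongs to a unit cell, and its ends are the cell's integer point or nodes of walls that contain the cell's facets. Its cost includes the prices.

\begin{lemma}
Some structured routing has expected cost $(1+O(\eps))\opt$. Every structured routing can be turned into a routing of no greater cost.
\end{lemma}
\begin{proof}
Moving a crossing to the nearest candidate costs $O(\sum_j 2^{-j}2^j/L^2)=O(1/L)$ in expectation. Wire every wall with more than $N_0$ crossings. The price is at most $2^j/L^2$ per crossing, which is again $O(1/L)$ in expectation.

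Divide every other wall into $K^{d-1}$ subcubes. In each subcube, repeatedly descend to the dyadic child with the most crossings, down to side $2^j/L^2$. Move all crossings of the subcube to a candidate in the cube reached.

For a crossing $x$, let $n_i$ be the number of crossings in the dyadic cube of side $2^i$ that contains $x$ in its hyperplane. If $x$ leaves the descending path at this cube, it moves by $O(2^i)$, and $n_{i-1}\le n_i/2$, $n_i\le N_0$ and $2^j\ge K2^i$. At most $\log N_0$ indices $i$ satisfy the first two conditions, and they are independent of $j$. So the expected displacement is $O(\log N_0/K)=O(\eps)$.

Conversely, decompose each color of a structured routing into at most $S$ simple paths and some closed walks. Complete each path through the contracted trees. The closed walks have even degree at each wired node, so adding each tree edge once or twice makes all their degrees even. Orient these edges along Euler tours. Each color uses each tree edge at most $S+2$ times.
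\end{proof}

\subsection{Dynamic Program}
The state of a cell specifies the nodes of the at most $2d$ walls that contain its facets. For each color it also specifies the load in the cell, the net flow at each node, the partition of the used nodes into components, and which components contain a terminal. We keep the degrees of the portals as well.

There are $\tO(1)$ sparse nodes. Their positions, flows and partitions have $2^{\tO(1)}$ possibilities. The $O(1)$ wired nodes and the loads have $n^{O(1)}$ possibilities. In the same way, a unit cell has $n^{O(1)}$ possible contents, which we enumerate.

When sibling cells are merged, they must agree on shared walls. At the walls between them we check flow conservation and pay the prices. We also check that no component is closed off without a terminal. This finds the best structured routing. Repeating with independent shifts proves Theorem~\ref{thm:few}.

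\section{Selecting an Approximate Circulation}\label{sec:circ}
Let $\Gamma$ be a simple graph with oriented straight edges in a cube of side $O(1)$. It has $n^{O(1)}$ vertices, no three collinear, on a lattice of spacing $n^{-O(1)}$. Edges are joined only at common endpoints. Integrals are over $\Gamma$ with respect to arc length. We write $f'$ for the derivative of $f$ along the edges, so $x'$ is the unit tangent.

Each edge has a bound $\capa\in[n^{-O(1)},n^{O(1)}]$ and a list of $n^{O(1)}$ \emph{options} in $[-\capa,\capa]^C$. Some of the $C$ coordinates are \emph{flow} coordinates and the others are \emph{cost} coordinates. A \emph{selection} is a piecewise constant function $F$ on $\Gamma$ whose value at each point is an option of that edge.

For a scalar function $G$ on $\Gamma$, let
\[\langle G,f\rangle=\int Gf',\qquad \|G\|_*=\sup\{\langle G,f\rangle : f:\RR^d\to\RR\text{ is 1-Lipschitz}\}.\]
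By Kantorovich--Rubinstein duality, $\|G\|_*$ is the cheapest transport that cancels the divergence of $G$. We call $G$ a \emph{circulation} if it is constant on edges and conserved at vertices.

\begin{theorem}\label{thm:circ}
Fix $d$ and $\delta\in(0,1)$. Suppose $C=\tO(1)$ and $\int\capa\le L^{O(1)}$, and let $b$ be a given vector. Suppose there is a selection $F^*$, constant on edges, with $\int|F^*|=\tO(1)$, whose flow coordinates are circulations and whose cost coordinates have integrals within $1/L$ of $b$. Then in time $n^{O(1)}\exp(L^{d/8+\delta})$ we can find, with probability at least $1/2$, a selection $F$ with
\[\|F^c\|_*\le L^{-\gamma}\ \text{ for each flow coordinate $c$},\qquad \Big|\int F^c-b^c\Big|\le L^{-\gamma}\ \text{ for each cost coordinate $c$}.\]
Here $\gamma>0$ depends only on $d$ and $\delta$.
\end{theorem}

\subsection{Cubes and boxes}
Let $\int\capa\le L^{c_0}$, and put $\nu=\capa/L^{c_0}$ and $\mu(X)=\int_X\nu$. Set
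\[T=\lceil L^{\delta/(4d+3)}\rceil,\qquad \kappa=T^{-2},\qquad \eta=T^{-4}.\]
Let $\Lambda\ge L^{C\log L}$ be a power of two with $\log\Lambda=\tO(1)$. Any fixed positive power of $\Lambda$ exceeds any fixed power of $L$.

\paragraph{Cubes.} Take nested grids whose cubes of level $t$ have side $L\Lambda^{T-t}$. We write $\ell_q$ for the side of a cube $q$ and $x_q$ for its center, and we ignore cubes that miss $\Gamma$. Since no three vertices are collinear, there is a level $t^*=T+O(L/\log\Lambda)$ at which the cubes meeting two or more edges have total measure at most $1/\Lambda$. We use levels $0$ to $t^*+T$.

We shift the grids so that no vertex lies on a face and $\Gamma$ lies in one cube of level $T$. We also require, at each level, that the points within distance $\ell_q\Lambda^{-0.1}$ of the faces have measure at most $\Lambda^{-0.05}$. A random shift has these properties with high probability.

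A \emph{window} consists of a cube $Q$ and the $T$ levels below it. In a window, $R$, $P$ and $p$ denote cubes that are $1$, $T-1$ and $T$ levels below $Q$. An error in a window is \emph{negligible} if it has a deterministic bound whose sum over all windows is $O(1/L)$. Each point lies in $O(L)$ windows. So errors $O(L^{-2}\mu(Q))$ are negligible, as are $\Lambda^{-0.01}\int_Q\capa$ and the integral of $\capa$ over the boundary layers above.

\paragraph{Boxes.} A \emph{shape} is an orthonormal frame together with numbers $\sigma_1,\dots,\sigma_d\in[L^{-1/2},2]$. Both are discretized to precision $L^{-3}$, so there are $L^{O(1)}$ shapes. Given a shape, we use coordinates in its frame and put
\[S_1=\sum_j\ln\frac{\sigma_j}{\sigma_{\min}},\qquad S_2=\sum_j\ln\frac{\sigma_{\max}}{\sigma_j},\qquad \lambda=\frac{S_2}{S_1+S_2},\]
with $\lambda=0$ if $S_1+S_2=0$.

A \emph{tree} for $Q$ has nodes $S$, each consisting of a box and a smooth weight $\chi_S$ supported in it. The root box contains $Q$, has sides proportional to $\sigma_j^\lambda$, and has diameter at most $L\ell_Q$. Its weight $\chi$ vanishes outside $Q$ and within distance $\ell_Q\Lambda^{-0.1}/2$ of $\partial Q$. It equals $1$ at points of $Q$ at twice that distance or more.

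To split $S$, take the direction $i$ that maximizes side length divided by $\sigma_i^\lambda$, and let $s$ be that side length. Choose one of $\Theta(1/\kappa)$ disjoint intervals of length $\kappa s$ in the middle third of the side. Let the \emph{ramp} $\rho_S(x_i)$ rise smoothly from $0$ to $1$ across that interval. The children have weights $\chi_S\rho_S$ and $\chi_S(1-\rho_S)$, and their boxes are the two overlapping parts of the box of $S$.

We stop when the diameter is at most $\ell_P\Lambda^{-0.3}$. The depth is $H=\tO(T)$, and the sides stay proportional to $\sigma_j^\lambda$ within a factor of $3$. Over all shapes and ramps, $Q$ has $2^{\tO(T)}$ possible nodes.

For a proper ancestor $N$ of $S$, let $\chi_S^N$ be the product $\chi_S$ with the factor $\rho_N$ or $1-\rho_N$ omitted. Summing $\chi_B^N$ over the leaves $B$ below either child of $N$ gives $\chi_N$.

Cover the box of $S$ by a grid with sides $\eta s\min(1,\sigma_j/\sigma_i)$. A \emph{tile} of $S$ is the union of the cubes $p$ whose centers lie in one grid cell.

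\begin{lemma}\label{lem:tiles}
A node has $O(\eta^{-d}L^{d/8})$ tiles.
\end{lemma}
\begin{proof}
The number of tiles is $O(\eta^{-d}e^{g(\ln\sigma_i)})$, where
\[g(y)=\sum_j\big(\lambda(\ln\sigma_j-y)_++(1-\lambda)(y-\ln\sigma_j)_+\big).\]
The function $g$ is convex. At $\ln\sigma_{\min}$ and at $\ln\sigma_{\max}$ it equals $S_1S_2/(S_1+S_2)$. This is at most $(S_1+S_2)/4=\frac d4\ln(\sigma_{\max}/\sigma_{\min})\le\frac d4\ln(2\sqrt L)$.
\end{proof}

\subsection{Linear Program}
We attach the following \emph{statistics} to a selection $F$ that is constant on edges.
\begin{itemize}
\item For a cube $q$: the vector $\int_qF^cx'$ for each flow coordinate and $\int_qF^c$ for each cost coordinate, rounded to multiples of $\mu(q)/L^{10}$. If $q$ has level $t^*$ and meets a single edge, we add the option of that edge. A \emph{history} of $q$ gives the values of the statistics of $q$ and of all cubes containing it.
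\item For a node $S$, its \emph{counters}: $\int\chi_SF^cx'$ for flow coordinates and $\int\chi_SF^c$ for cost coordinates. In addition, for each flow coordinate, proper ancestor $N$ and tile $Y$ of $N$, there is a counter $\int_Y\chi_S^N\rho_N'F^c$. Counters are rounded to $\tO(T)$ bits, enough to make their errors negligible even when summed over a whole tree.
\end{itemize}
Consider the statistics in the history of a cube $p$, together with the counters of one possible node and of a possible pair of its children, for the cube $T$ levels above $p$. An \emph{event} $a$ assigns values to a subset of such a collection.

The program has nonnegative variables $z(a)$ and $z(a,e,o)$ for events $a$, edges $e$ and options $o$ of $e$. We require $z(\emptyset)=1$ and $\sum_oz(a,e,o)=z(a)$. Both kinds of variables must be consistent under summing out a statistic. We read $z$ as giving probabilities, and let $F_a(e)=\sum_oo\,z(a,e,o)/z(a)$ be the conditional mean. We impose the following constraints, which are linear after multiplying by $z(a)$.
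\begin{enumerate}
\item The flow coordinates of $F_a$ are circulations, and its cost integrals are within $1/L$ of $b$.
\item Each integral fixed by $a$ has the stated value on $F_a$, up to its rounding error. An option fixed by $a$ has conditional probability one.
\item The unconditional expectation of $\int|F|$ is at most the promised bound $\tO(1)$.
\end{enumerate}
The selection $F^*$ gives a feasible solution. We compute any feasible solution.

\paragraph{Weights and energy.} For a history $h$, a coordinate $c$ and a sign, let $w_h^{c,\pm}=\nu+\EE[(F^c)^\pm\mid h]$. Let $w_h$ be the sum of these $2C$ functions, and let $W_h$ be the maximum of $w$ over all prefixes of $h$. We write $W(q)=\int_qW$.

Along the histories of the cubes containing a given point, each $w^{c,\pm}$ is a martingale with values in $[\nu,L^{O(1)}\nu]$. By Doob's maximal inequality, the final weight $W_\infty$ at that point has expectation $O(\log L)\,w_\emptyset$. Hence
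\begin{equation}\label{eq:mass}
\EE\int W_\infty=\tO(1).
\end{equation}
Let $\Phi_t=\EE\int\sum_{c,\pm}w^{c,\pm}\ln(w^{c,\pm}/\nu)$, where each point uses the history of its cube of level $t$. This entropy is nondecreasing in $t$ and lies between $0$ and $\tO(1)$.

For prefixes $h_1,h_2$ of a history of $p$, define the \emph{energy}
\[\calD_p(h_1,h_2)=\int_p\frac{|F_{h_2}-F_{h_1}|^2}{w_{h_1}+w_{h_2}}.\]
We have $(y-y_0)^2/(y+y_0)\le 2(y\ln(y/y_0)-y+y_0)$. So the expected total energy between two levels is at most a constant times the entropy gained between them. The same holds inside a cube, conditioned on its history.

Choose $t_0\in\{1,\dots,T\}$ so that $\sum_{t\equiv t_0\ (\mathrm{mod}\ T)}(\Phi_{t+1}-\Phi_{t-1})=\tO(1/T)$. We use the windows that start at levels $t_0,t_0+T,\dots$, until level $t^*$ is reached. For a window $Q$ with history $h$, let $e_Q$ be the expected entropy gained in it, given $h$. Let $e_Q^\circ$ be the part gained in its first and last levels. Then
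\begin{equation}\label{eq:energy}
\EE\sum_Qe_Q=\tO(1),\qquad \EE\sum_Qe_Q^\circ=\tO(1/T).
\end{equation}

\subsection{Conductance}
For a cube $q$ and weights $W$, let $y_q:\Gamma\cap q\to q$ minimize $\int_qW|y'|^2$ subject to $y(x)=x$ on $\partial q$. Truncating coordinates shows that restricting the values to $q$ loses nothing. Define the \emph{conductance matrix}
\[A(q,W)=\int_qW\,y_q'y_q'^{\top},\qquad \hat A(q,W)=A(q,W)+\frac{W(q)}{L}I.\]
Then $\xi^\top A\xi$ is the least value of $\int_qWg'^2$ with $g=\xi\cdot x$ on $\partial q$. So $A$ is increasing in $W$, and $\tr A\le W(q)$.

For a circulation $G$ we have $\int_qGx'=\int_qGy_q'$, since $x-y_q$ vanishes on $\partial q$. Therefore
\begin{equation}\label{eq:vel}
\Big(\int_qGx_j'\Big)^2\le A_{jj}(q,W)\int_q\frac{G^2}{W}.
\end{equation}
In a window, the functions $y_p$ fit together into a continuous function on $\Gamma\cap Q$. Since $y_Q$ is a minimizer,
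\begin{equation}\label{eq:sub}
\sum_pA(p,W)-A(Q,W)=\sum_p\int_pW(y_p-y_Q)'(y_p-y_Q)'^{\top}.
\end{equation}

Fix a window $Q$ with history $h$. Write $W=W_h$, $\Sigma=\hat A(Q,W)/W(Q)$ and $\bm(p)=\mu(p)W(Q)/\mu(Q)$. The eigenvalues of $\Sigma$ lie in $[1/L,2]$. The \emph{shape of the window} is one in which $\Sigma^{1/2}=\mathrm{diag}(\sigma_j)+O(L^{-3})$. For a history $h_p$ of $p$ extending $h$, define
\begin{align*}
\Psi(p)&=\tr\big(A(p,W_{h_p})-A(p,W)\big)+W_{h_p}(p)-W(p),\\
\Theta(p)&=\big\|\hat A(p,W)^{1/2}-(\bm(p)\Sigma)^{1/2}\big\|_F^2+\int_pW|y_p'-y_Q'|^2+\frac{W(p)+\bm(p)}L+\EE[\Psi(p)\mid h].
\end{align*}
Let $\Theta_Q=\sum_p\Theta(p)$. This measures how far the window is from a uniform medium with conductance $\Sigma$. Squaring $\hat A(p,W)^{1/2}$ gives
\begin{equation}\label{eq:entries}
\big|A_{ij}(p,W)-\bm(p)\sigma_j^2\delta_{ij}\big|\lesssim\max(\sigma_i,\sigma_j)\sqrt{\bm(p)\Theta(p)}+\Theta(p).
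\end{equation}

\begin{lemma}\label{lem:theta}
$\EE\sum_Q\Theta_Q=\tO(1)$.
\end{lemma}
\begin{proof}
By \eqref{eq:sub}, the second and fourth terms of $\Theta$ are increments of $\sum_q\tr A(q)$ and of $\sum_qW(q)$. They telescope, and \eqref{eq:mass} bounds their sum. The third term sums to $\tO(1)$ because each point lies in $O(L)$ windows.

For the first term, let $D(X\|Y)=\tr(X\ln X-X\ln Y-X+Y)$. If $X$ and $Y$ have eigenpairs $(\alpha_i,u_i)$ and $(\beta_j,v_j)$, then
\[D(X\|Y)=\sum_{i,j}(u_i\cdot v_j)^2\Big(\alpha_i\ln\frac{\alpha_i}{\beta_j}-\alpha_i+\beta_j\Big)\ge\sum_{i,j}(u_i\cdot v_j)^2(\sqrt{\alpha_i}-\sqrt{\beta_j})^2=\|X^{1/2}-Y^{1/2}\|_F^2.\]
Put $\Ent(q,W)=\tr\big(\hat A\ln(\hat A/\mu(q))\big)$. All eigenvalues of $\hat A/\mu(q)$ lie in $[1/L,L^{O(1)}]$. With $M=\sum_p\hat A(p,W)-\hat A(Q,W)\succeq0$, we get
\begin{align*}
\sum_pD\big(\hat A(p,W)\,\|\,\bm(p)\Sigma\big)&=\sum_p\Ent(p,W)-\Ent(Q,W)-\tr\Big(M\Big(\ln\frac{\hat A(Q,W)}{\mu(Q)}+I\Big)\Big)\\
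&\le\sum_p\Ent(p,W)-\Ent(Q,W)+O(\log L)\tr M.
\end{align*}
Replacing $W$ by $W_{h_p}$ changes $\Ent(p)$ by $O(\log L)\Psi(p)$. So this bound also telescopes, up to $O(\log L)$ times terms already bounded. Finally, $|\Ent(q,W)|=O(\log L)W(q)$.
\end{proof}

For a 1-Lipschitz $f$, let $\calE(f)=\int_QWf'^2$. Let $E$ be a standard exponential variable and let $g_1,\dots,g_d$ be standard Gaussians, all independent. Define
\[Z_{\tau,\theta}=\tau\sqrt{2E}\,\big(\max(\sigma_j,\theta)g_j\big)_{j=1}^d,\qquad U_\tau(x)=\EE|f(x+Z_{\tau,0})-f(x)|.\]
Since $\sigma_j$ can be small, the next lemma says that $f$ oscillates little on boxes that are long in the conducting directions.

\begin{lemma}[Poincar\'e inequality]\label{lem:poin}
If $\ell_p\Lambda^{0.1}\le\tau\le\ell_Q\Lambda^{-0.2}$, then, summing over the cubes $p$ that meet the support of $\chi$,
\[\sum_p\bm(p)\,U_\tau(x_p)^2\lesssim\tau^2\log L\cdot(\calE(f)+\Theta_Q).\]
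\end{lemma}
\begin{proof}
Fix $\theta\in[L^{-1/2},2]$, and put $s_j=\max(\sigma_j,\theta)$ and $\omega=\tau\theta$. We show that the cubes with $U_\tau(x_p)\ge C_1\omega$ have total $\bm$-measure $O((\calE(f)+\Theta_Q)/\theta^2)$, for a constant $C_1$. Summing over dyadic $\theta$ then proves the lemma, because $U_\tau\lesssim\tau$ and $W(Q)/L\le\Theta_Q$.

Let $\phi(x,c)$ be $|f(x)-c|$ mollified in both variables at scale $r=\tau/L^{10}$. Let $u(x,c)=\EE\,\phi(x+Z_{\tau,\theta},c)$. This is the resolvent of a heat semigroup, so
\[\tau^2\sum_js_j^2\partial_j^2u=u-\phi.\]
The $j$-th partial derivative of the density of $Z_{\tau,\theta}$ has $L^1$ norm $O(1/(\tau s_j))$. Putting one derivative on this density and the other on $\phi$ gives
\[|\nabla_xu|,|\partial_cu|\le1,\qquad|\partial_i\partial_ju|\lesssim\frac1{\tau\max(s_i,s_j)},\qquad|\partial_c\partial_ju|\lesssim\frac1{\tau s_j}.\]
Third derivatives are $O(r^{-2})$. Moreover $\phi(x,f(x))=O(r)$, and $|u(x,f(x))-U_\tau(x)|\lesssim\omega$ because $\EE|Z_{\tau,\theta}-Z_{\tau,0}|\lesssim\omega$.

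On $\Gamma\cap p$ we evaluate $u$ and its derivatives at $(y_p(x),f(x))$. This point is within $O(\ell_p)$ of $(x_p,f(x_p))$. Let $\psi$ rise linearly from $0$ at $C_0\omega$ to $1$ at $2C_0\omega$, for a large constant $C_0$. Let $\beta$ be a cutoff that vanishes near $\partial Q$, equals $1$ on the cubes in the statement, and has gradient $O(\Lambda^{0.1}/\ell_Q)$. Put $\zeta=\beta\psi(u)$.

Since $y_Q$ is a minimizer, $\sum_i\int Wy_{Q,i}'(\zeta\,\partial_iu)'=0$. Expanding gives $I_1+I_2+I_3+I_4=0$, where
\begin{align*}
I_1&=\sum_{i,j}\int\zeta W\,y_{Q,i}'y_{p,j}'\,\partial_i\partial_ju,&
I_2&=\sum_i\int\zeta W\,y_{Q,i}'f'\,\partial_c\partial_iu,\\
I_3&=\int\beta\,\dot\psi(u)W(\nabla u\cdot y_Q')(\nabla u\cdot y_p'+\partial_cu\,f'),&
I_4&=\int\beta'\psi(u)W\,\nabla u\cdot y_Q'.
\end{align*}
We may treat $\zeta$ and the Hessian of $u$ as constant on each $p$. The error is $O(W(Q)\ell_p/r^2)=O(\Theta_Q/\omega)$. Let $m_\zeta=\sum_p\zeta(p)\bm(p)$.

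By \eqref{eq:entries} and Cauchy--Schwarz, $\int_pWy_{Q,i}'y_{p,j}'$ differs from $\bm(p)s_j^2\delta_{ij}$ by
\[O\Big(\max(s_i,s_j)\sqrt{\bm(p)\Theta(p)}+\Theta(p)+\theta^2\bm(p)\Big).\]
Multiplied by $|\partial_i\partial_ju|$, this is $O(\omega\bm(p)/\tau^2+\Theta(p)/\omega)$. Where $\zeta>0$ we have $u\ge C_0\omega$. So the resolvent identity gives
\[I_1\ge(C_0-O(1))\,\omega m_\zeta/\tau^2-O(\Theta_Q/\omega).\]
Next, $\int_pWy_{Q,i}'^2\lesssim\sigma_i^2\bm(p)+\Theta(p)$, so
\[|I_2|\lesssim\sum_i\int\zeta W\Big(\frac{\omega\,y_{Q,i}'^2}{\tau^2s_i^2}+\frac{f'^2}\omega\Big)\lesssim\frac{\omega m_\zeta}{\tau^2}+\frac{\calE(f)+\Theta_Q}\omega.\]
The product in $I_3$ has the form $v(v+v_1)\ge-v_1^2/4$, with $|v_1|\le|y_p'-y_Q'|+|f'|$. Hence $I_3\ge-O((\calE(f)+\Theta_Q)/\omega)$. Finally, $|I_4|\lesssim W(Q)\Lambda^{0.1}/\ell_Q\lesssim\Theta_Q/\omega$.

For large $C_0$ these bounds give $m_\zeta\lesssim(\calE(f)+\Theta_Q)/\theta^2$. Since $\zeta=1$ on the cubes with $U_\tau(x_p)\ge C_1\omega$, the claim follows.
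\end{proof}

Let $K_\tau=\prod_j[-\tau\sigma_j,\tau\sigma_j]$. Let $f_\tau$ be the convolution of $f$ with a fixed smooth probability density scaled to $K_\tau$. It is 1-Lipschitz, its Hessian is $O(\sqrt L/\tau)$, and $|f-f_\tau|\lesssim\tau$. The density of $Z_{\tau,0}$ is $\Omega(1/\mathrm{vol}(K_\tau))$ on $3K_\tau$. So whenever $x-\tilde x\in K_\tau$,
\begin{equation}\label{eq:osc}
|f(x)-f(\tilde x)|\lesssim U_\tau(x)+U_\tau(\tilde x),\qquad|f(x)-f_\tau(x)|\lesssim U_\tau(x),\qquad|\partial_jf_\tau(\tilde x)|\lesssim\frac{U_\tau(x)}{\tau\sigma_j}.
\end{equation}

\subsection{Rounding}
Sample a history for the single cube of level $t_0$. Then process each window $Q$, with history $h$, as follows. All sampling uses the linear program and is conditioned on $h$.
\begin{enumerate}
\item Compute the shape of the window. Build a tree, choosing each ramp uniformly at random.
\item Sample the counters of the root. Given the counters of a node, jointly sample those of its two children.
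\item Call a leaf $B$ \emph{inner} if its box lies in one cube $P$. For an inner leaf, sample a history $h_P^B$ of $P$ given the counters of $B$.
\item Call $p$ \emph{regular} if $\chi_B=1$ on $p$ for some inner leaf $B$. In that case sample the history $h_p$ given $h_P^B$. Otherwise sample $h_p$ given only $h$.
\end{enumerate}
Let $a_S$ be the event consisting of $h$ and the counters of $S$, together with $h_P^B$ if $S$ is an inner leaf $B$. Given the tree, each $a_S$ and each $h_p$ has exactly the distribution prescribed by the program. So the change made in the window,
\[\Delta_Q=\sum_p\mathbf 1_p\,(F_{h_p}-F_h),\]
has mean zero given all earlier windows.

By constraint 2, the following hold up to negligible errors. Each counter of a node is the sum of the corresponding counters of its children. The two children of a node $N$ have equal counters for each tile of $N$, since both counters are the same integral.

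\subsection{Structure Theorem}
Fix a window $Q$ and its history. A random functional $X$ is \emph{controlled by} $\varrho$ if there are random variables $\xi$ and $\Theta'$, with $\EE\xi^2=\tO(\varrho)$ and $\EE\Theta'=\tO(\Theta_Q)$, such that for all 1-Lipschitz $f$ simultaneously,
\[|X(f)|\le\xi\sqrt{\calE(f)+\Theta'}+\text{negligible}.\]
By Cauchy--Schwarz, a sum of $M$ functionals controlled by $\varrho$ is controlled by $M^2\varrho$. We fix a coordinate of $F$ and drop it from the notation.

\begin{lemma}\label{lem:pair}
Let the weights $\alpha_S(p)\ge0$ be determined by the tree, vanish unless $p$ meets the support of $\chi$, and satisfy $\sum_S\alpha_S(p)=O(1)$. Fix two levels of the window, let $h_1,h_2$ be the corresponding prefixes of a history of $p$, and put
\[v_S(p)=\EE\Big[\int_p(F_{h_2}-F_{h_1})x'\ \Big|\ a_S\Big],\]
where the expectation is that of the program. Let $V$ be a sum of at most two functions $U_\tau/\tau$, with $\tau$ as in Lemma~\ref{lem:poin}. Then
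\[\sum_{S,p}\alpha_S(p)\sum_j|v_{S,j}(p)|\min\big(1,V(x_p)/\sigma_j\big)\]
is controlled by the entropy gained in $Q$ between the two levels.
\end{lemma}
\begin{proof}
Apply \eqref{eq:vel} with the weights $W_{h_p}\ge(w_{h_1}+w_{h_2})/2$, and then \eqref{eq:entries}. This gives
\[v_{S,j}(p)^2\lesssim\EE[\calD_p(h_1,h_2)\mid a_S]\cdot\big(\sigma_j^2\bm(p)+\Theta(p)+\EE[\Psi(p)\mid a_S]\big).\]
By Cauchy--Schwarz, the square of the sum is at most a constant times
\[\Big(\sum_{S,p}\alpha_S(p)\EE[\calD_p\mid a_S]\Big)\Big(\sum_p\bm(p)V(x_p)^2+\Theta_Q+\sum_{S,p}\alpha_S(p)\EE[\Psi(p)\mid a_S]\Big).\]
Apply Lemma~\ref{lem:poin} to the term with $V$. The other terms do not depend on $f$, and they have the required expectations.
\end{proof}

\begin{theorem}[Structure Theorem]\label{thm:struct}
For a flow coordinate, $\langle\Delta_Q,f\rangle$ is controlled by $e_Q^\circ+e_Q/T$. For a cost coordinate, $\int\Delta_Q$ obeys the same bound with $W(Q)$ in place of $\calE(f)$.
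\end{theorem}
\begin{proof}
For a node $S$, let $G_S=F_{a_S}-F_h$. Let $X_B=F_{h_P^B}-F_h$ for an inner leaf, and $X_B=G_B$ for any other leaf. Consider first a flow coordinate, so that all these functions are circulations. For any circulation $G$,
\begin{equation}\label{eq:parts}
\langle\chi_BG,g\rangle=-\int G\chi_B'g.
\end{equation}
Put $\tau_*=\ell_Q\Lambda^{-0.4}$ and $g=f-f_{\tau_*}$. We bound the four terms of
\[\langle\Delta_Q,f\rangle=\Big\langle\Delta_Q-\sum_B\chi_BX_B,f\Big\rangle+\sum_B\langle\chi_B(X_B-G_B),f\rangle+\sum_B\langle\chi_BG_B,f_{\tau_*}\rangle+\sum_B\langle\chi_BG_B,g\rangle.\]
We repeatedly use $\sum_B|\nabla\chi_B|\le\Lambda^{0.31}/\ell_P$ and $\ell_p=\ell_P/\Lambda$.

\emph{First term.} The cubes near $\partial Q$ or near faces of the cubes $P$ contribute negligibly. On a regular cube, the function being paired with $f$ is $F_{h_p}-F_{h_P^B}$. The total energy of these functions has expectation $O(e_Q^\circ)$.

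Any other cube is irregular only if a ramp meets it on its way down the tree. This has probability $O(\kappa H)=\tO(1/T)$. On such a cube the function is $F_{h_p}-F_h$ minus a convex combination of the $X_B$. Given the tree, these have the distributions prescribed by the program, so their total energy has expectation $\tO(e_Q/T)$.

For a difference $F_{h_2}-F_{h_1}$ on $p$ we use Cauchy--Schwarz with the weights $w_{h_1}+w_{h_2}$. Since $|f'|\le1$,
\[\int_p(w_{h_1}+w_{h_2})f'^2\le2\int_pWf'^2+\int_p\big((w_{h_1}-W)_++(w_{h_2}-W)_+\big).\]
The last integral has expectation at most $2\Theta(p)$. So the first term is controlled by $e_Q^\circ+e_Q/T$.

\emph{Second term.} Let $\tau=\ell_P\Lambda^{-0.6}$. By \eqref{eq:parts}, replacing $f$ by $f_\tau$ causes a negligible error. So does replacing $\chi_B\nabla f_\tau$ on each $p$ by its value at $x_p$. By constraint 2, conditioned on a history of $p$, the integral $\int_pFx'$ is fixed up to rounding. Hence, for an inner leaf,
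\[\int_p(G_B-X_B)x'=\EE\Big[\int_p(F_{h_p}-F_{h_P^B})x'\ \Big|\ a_B\Big]+O(\mu(p)/L^{10}).\]
By \eqref{eq:osc}, Lemma~\ref{lem:pair} applies with $\alpha_B(p)=\chi_B(x_p)$ and $V=U_\tau/\tau$. The term is controlled by $e_Q^\circ$.

\emph{Third term.} Group the leaves by their highest ancestor $S$ of diameter at most $\ell_Q\Lambda^{-0.6}$. Up to negligible errors, $\nabla f_{\tau_*}$ is constant on the box of $S$. Since counters add up, we can replace $\sum_{B\text{ below }S}\int\chi_BG_Bx'$ by $\int\chi_SG_Sx'$.

Again up to negligible errors, $\chi_S\nabla f_{\tau_*}$ is constant on each cube $R$. Also $\int_RG_Sx'=\EE[\int_R(F_{h_R}-F_h)x'\mid a_S]$, where $h_R$ is the history of $R$. Split this integral over the cubes $p\subset R$. Lemma~\ref{lem:pair} applies with $\alpha_S(p)=\chi_S(x_p)$ and $V=U_{\tau_*}/\tau_*$. The term is controlled by $e_Q^\circ$.

\emph{Fourth term.} Apply \eqref{eq:parts} and the product rule. We have $|g|\lesssim\tau_*$. So the contributions of $\nabla\chi$, and of the ramps of nodes with diameter at least $\ell_Q\Lambda^{-0.3}$, are negligible. Each remaining node $N$ contributes
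\begin{equation}\label{eq:node}
\sum_{Y}\ \sum_{B\text{ below }N}\pm\int_Y\chi_B^N\rho_N'\,G_B\,g,
\end{equation}
where $Y$ ranges over the tiles of $N$, and the sign depends on the child of $N$ above $B$. If $g$ is replaced by $1$, the inner sum is the difference between the two children's counters for $Y$, which is negligible. So we may subtract from $g$ a value $c_Y$ of $g$ on each tile.

Suppose $N$ is split in direction $i$, where its side is $s$. Let $\tau$ be $\eta s/\sigma_i$ rounded up to a power of two, and let $V=U_\tau/\tau+U_{\tau_*}/\tau_*$. Two centers $x,\tilde x$ of cubes in one tile satisfy $x-\tilde x\in K_\tau$ and $|x-\tilde x|\lesssim\eta s$. We claim that
\[|g(x)-g(\tilde x)|\lesssim\tau\,(V(x)+V(\tilde x)).\]
If $\tau\le\tau_*$, apply the first bound of \eqref{eq:osc} to $f$ and the third to $f_{\tau_*}$. If $\tau>\tau_*$, apply the second bound at scale $\tau_*$.

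Let $c_Y$ be the value of $g$ at the center in $Y$ that minimizes $V$. Since $|\partial_i\rho_N|\lesssim1/(\kappa s)$,
\[|\partial_i\rho_N(x_p)|\,|g(x_p)-c_Y|\lesssim\frac\eta\kappa\min\big(1,V(x_p)/\sigma_i\big).\]
As before, we can replace $\chi_B^N\partial_i\rho_N\,(g-c_Y)$ on each $p$ by its value at $x_p$. We can also replace $\int_pG_Bx'$ by $\EE[\int_p(F_{h_p}-F_h)x'\mid a_B]$.

Group the nodes by $\tau$. There are $\tO(T)$ groups, and each root-to-leaf path has $O(1)$ nodes in a group. For one group, the weights $\alpha_B(p)=\sum_N\chi_B^N(x_p)$ therefore sum over $B$ to $O(1)$. By Lemma~\ref{lem:pair}, the sum of \eqref{eq:node} over a group is controlled by $(\eta/\kappa)^2e_Q$. The whole term is controlled by $(T\eta/\kappa)^2e_Q=e_Q/T^2$.

\emph{Cost coordinates.} The first term is bounded as above, with $1$ in place of $f'$. For the second, replace $\chi_B$ by $\chi_B(x_p)$ on each $p$, use the statistic $\int_pF$, and apply the Cauchy--Schwarz bound used for the first term. What remains is $\sum_B\int\chi_BG_B$. Since counters add up, this equals $\int\chi G_{\mathrm{root}}$ up to a negligible error. That integral is negligible because $h$ fixes $\int_QF$.
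\end{proof}

\subsection{Adding up the errors}
We now prove the guarantee of Theorem~\ref{thm:circ}. For a flow coordinate, Theorem~\ref{thm:struct} and scaling give
\[|\langle\Delta_Q,f\rangle|\le\xi_Q\sqrt{\calE(f)}+r_Q\,\mathrm{Lip}(f)\]
for all Lipschitz $f$, where $r_Q=\xi_Q\sqrt{\Theta'_Q}+\text{negligible}$. By \eqref{eq:energy} and Lemma~\ref{lem:theta},
\[\EE\sum_Q\xi_Q^2=\tO(1/T),\qquad\EE\sum_Qr_Q=\tO(T^{-1/2}).\]
By the Hahn--Banach theorem, a functional bounded by a sum of two seminorms is a sum of two functionals, each bounded by one of them. So
\[\langle\Delta_Q,f\rangle=\int_QJ_Qf'+J_Q^\circ(f),\qquad\int_Q\frac{J_Q^2}{W}\le\xi_Q^2,\qquad|J_Q^\circ(f)|\le r_Q\,\mathrm{Lip}(f).\]
Since $\Delta_Q$ has mean zero given the earlier windows, we may subtract the conditional means of $J_Q$ and $J_Q^\circ$. This at most doubles the bounds in expectation.

Fix a point of $\Gamma$, with windows $Q_1,Q_2,\dots$ and weights $W_1\le W_2\le\cdots$. The weight $W_s$ is known before $Q_s$ is processed. So $M_t=\sum_{s\le t}J_{Q_s}/\sqrt{W_s}$ is a martingale. Summation by parts gives $|\sum_sJ_{Q_s}|\le2\sqrt{W_\infty}\max_t|M_t|$. By Cauchy--Schwarz, Doob's $L^2$ inequality and \eqref{eq:mass},
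\[\EE\int\Big|\sum_QJ_Q\Big|\lesssim\Big(\EE\int W_\infty\Big)^{1/2}\Big(\EE\sum_Q\xi_Q^2\Big)^{1/2}=\tO(T^{-1/2}).\]
Hence $\EE\|\sum_Q\Delta_Q\|_*=\tO(T^{-1/2})$. For a cost coordinate, take $J_Q$ to be a multiple of $W$. The same argument gives $\EE|\sum_Q\int\Delta_Q|=\tO(T^{-1/2})$.

The rounding starts from some $F_h$ satisfying constraint 1, and adds $\sum_Q\Delta_Q$ to it. On each final cube that lies in a single-edge cube of level $t^*$, the result is an option. Elsewhere we choose any option, at negligible cost. Markov's inequality gives the guarantee with $\gamma=\delta/(4(4d+3))$.

\subsection{Time Complexity}
Apart from the one option at level $t^*$, the statistics of a cube take at most $\Lambda$ values. There are $O(T+L/\log\Lambda)$ levels. So there are $n^{O(1)}$ cubes and histories, and $n^{O(1)}$ subsets of a history.

By Lemma~\ref{lem:tiles}, a node has $\tO(T\eta^{-d}L^{d/8})$ counters, each of $\tO(T)$ bits. The program therefore has size
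\[n^{O(1)}\exp\big(\tO(T^{4d+2}L^{d/8})\big).\]
Solving and rounding take time polynomial in this size, which is $n^{O(1)}\exp(L^{d/8+\delta})$ by the choice of $T$. This proves Theorem~\ref{thm:circ}.

\section{Extension to CVRP}\label{sec:cvrp}
We now prove Theorem~\ref{thm:all}. Let $m=n/k$. Since distances are bounded, $\opt=\Omega(m)$.

If $m$ is bounded by a constant, some optimal solution has at most $2m+1$ tours. We apply Theorem~\ref{thm:few} with one color per tour, and with the depot as the only terminal.

If the optimal TSP tour is longer than $m/\eps$, then Arora's PTAS followed by tour partitioning suffices. Otherwise $\opt=\Theta(m)$. We then fix the constants in this estimate and choose a smaller $\eps$. It remains to achieve additive error $O(\eps m)$.

If $k$ is bounded by a constant and $m$ is large, there is a tour of length $O(n^{1-1/d})\le\eps m$, and tour partitioning suffices again. So assume that $m$ and $k$ both exceed large constants.

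\subsection{From tours to colors}
Let $\beta=\eps^8$, with $\eps$ a power of two. At extra cost $O(\eps m)$, split the optimal tours into $O(m)$ tours of length at most $1/\eps$. Cut each of them into $O(1/(\eps\beta))$ segments, each of length at most $\beta$ and with at most $\beta k$ clients. There are $O(m/\beta)$ segments in total. Move the cut points to a grid of spacing $\beta^2$ that contains the depot, at cost $O(\beta m)$.

The \emph{color} $c$ of a segment consists of its ends $a_c,b_c$ and its load $q_c$, rounded up to a multiple of $\beta^2k$. The rounded loads of a tour sum to $(1+O(\beta/\eps))k$ or less. There are $O(1)$ colors and $O(1)$ possible color sequences of tours. We guess the number of tours with each sequence. This determines the number $m_c$ of segments of color $c$.

Form a routing instance with the colors that occur. Color $c$ has supply $m_c$ at $a_c$ and $-m_c$ at $b_c$, has load bound $m_cq_c$, and may serve the clients within distance $2\beta$ of $a_c$. Its optimum $\opt'$ is at most $\opt+O(\eps m)$.

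Root a minimum spanning tree of the clients and the depot at the depot. Let $\pi(x)$ be $m/n$ plus the length of the edge from client $x$ to its parent. The total $\pi$-weight is $O(m)$. A routing is \emph{$\alpha$-feasible} if it omits clients of $\pi$-weight $O(\alpha m)$ and exceeds the load bounds by $O(\alpha n)$ in total.

\begin{lemma}\label{lem:balance}
An $\eps^2$-feasible routing of cost $Z=O(m)$ yields a CVRP solution of expected cost $Z+O(\eps m)$.
\end{lemma}
\begin{proof}
For now, do not count the clients in excess of the load bounds. Decompose color $c$ into $m_c$ walks from $a_c$ to $b_c$. Cut each walk into pieces with at most $\sqrt\beta k$ counted clients. Turn all pieces but the last into closed walks through $a_c$, and start the last at $a_c$. There are $O(m/\sqrt\beta)$ cuts, each of cost $O(\beta)$.

The guessed tours have $m_c$ slots of color $c$. Assign the open walks to these slots by a random bijection. Assign each closed walk to an independent random slot. The load of a tour has mean at most $(1+O(\beta/\eps))k$ and variance $O(\sqrt\beta k^2)$.

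Attach the omitted clients by doubling their parent edges, at cost $O(\eps^2m)$. Counting all clients, the total excess $X$ of the tours over $k$ has expectation $O(\eps^2n)$.

Apply tour partitioning to each tour whose excess is more than $\eps k$. This costs $O(X/(\eps k))$ in total. A tour with excess $x\le\eps k$ contains $1/\eps$ disjoint blocks of $x$ consecutive clients. Remove its shortest block. The removed blocks have total length $O(\eps m)$. Join them by a tour of length $O(m^{1-1/d})\le\eps m$ through the depot and their first clients, and apply tour partitioning.
\end{proof}

Theorem~\ref{thm:all} now follows from the next lemma, with $\alpha$ small in terms of $\eps$. We keep the cheapest solution over all guesses, and repeat the random steps to raise the success probability. From here on, constants may depend on $\eps$ but not on $\alpha$, except inside $\tO(\cdot)$ and in running times.

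\begin{lemma}\label{lem:route}
For any constant $\alpha>0$, an $\alpha$-feasible routing of cost $\opt'+O(\alpha m)$ can be found in time $n^{O(1)}\exp(L^{d/8+\delta})$ with probability at least $1/2$.
\end{lemma}

If $m\le L^3$, this follows from Theorem~\ref{thm:few}. The rest of the section treats $m>L^3$. We take $\alpha$ to be a power of two.

\subsection{Creating atoms}
Call a dyadic cube $q$ of side $s$ \emph{light} if $\pi(5q)\le L^2s$, or if $s$ is less than a tenth of the lattice spacing. There are $O(L)$ levels, so the sides of the cubes that are not light sum to $O(m/L)$. It follows that the sides of the maximal light cubes also sum to $O(m/L)$, and that their centers are joined by a tree of length $O(m/L)$.

Let $\zeta=\Theta(\alpha/\log L)$ be a power of two. Process the maximal light cubes by decreasing size, skipping those with no unprocessed client. For a cube $q$ of side $s$, let $q_j$ be $q$ enlarged by $j\zeta s$ on all sides. Let $\pi_j$ be $s$ plus the weight of the unprocessed clients in $q_j$. Since $q$ is light, some $j<1/\zeta$ has $\pi_{j+1}\le(1+\alpha)\pi_j$.

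The unprocessed clients in $q_j$ form an \emph{atom} $A$, with size $s_A=s$ and box $\Box_A=q_j$. The unprocessed clients in $q_{j+1}\setminus q_j$ are omitted. In total we omit weight $O(\alpha m)$.

Clients of later atoms are at distance at least $\zeta s_A$ from $\Box_A$. So if the box of a later atom meets $\Box_A$, then that atom has size $\Omega(\zeta s_A)$. Hence each box meets $O(\log(1/\zeta))$ earlier boxes. We can thus divide the atoms into $\tO(1)$ \emph{classes}, each with pairwise disjoint boxes.

Divide $\Box_A$ into cubes of side $\alpha\zeta s_A$, and call their centers the \emph{portals} of $A$. There are $\tO(1)$ portals, with an even number per side, so their grid graph has a Hamiltonian cycle $\gamma_A$. Put
\[V_A=\frac{\pi(A)+s_A}{\alpha\zeta s_A},\qquad\text{so that}\quad\sum_AV_As_A=\tO(m).\]
Let $\bud(q)$ be the sum of $V_As_A$ over the portals in a dyadic cube $q$, where $A$ is the atom of the portal, plus $m$ for each terminal in $q$.

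\paragraph{A structured routing.} Decompose an optimal routing into $O(m)$ walks. Shortcut them past the omitted clients, and so that each color serves each location only once. A \emph{run} is a maximal sequence of consecutive clients from one atom.

A run of $A$ that is not last in its walk is followed by an edge of length at least $\zeta s_A$. So the sizes $s_A$, summed over all runs, total $O(m/\zeta)$. At extra cost $O(\alpha m)$ we can therefore start and end each run at the nearest portal of its atom. The walks now consist of runs and of straight \emph{links} between portals and terminals.

We omit three more kinds of atoms from this routing, shortcutting the links.
\begin{itemize}
\item Atoms with more than $V_A$ runs.
\item Atoms whose runs have total length more than $V_As_A/2$.
\item Atoms with a portal in a dyadic cube $q$ such that the walks have length more than $L^2\bud(q)$ inside $3q$.
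\end{itemize}
The first two kinds have weight $O(\alpha m)$, by the definition of $V_A$. For the third kind we use dyadic cubes down to side $n^{-O(1)}$, far below the spacing of the portals. These have $O(L)$ levels, so the weight omitted is $O(m/L)$. No such cube contains a terminal.

Afterwards, at most $L^2\bud(q)/s$ links of length at least $s$ have an end in a cube $q$ of side $s$. Indeed, each such link replaces a separate piece of a walk that has length at least $s$ inside $3q$. Also, each remaining atom has at most $\min(V_A,L^3)$ runs: either $V_A=\tO(L^2)$, or the atom is a single location with at most one run per color.

\subsection{Building the graph}
\paragraph{Atoms.} A \emph{choice} for $A$ is either to omit it, or to specify the following for each color: supplies at the portals of total absolute value at most $2\min(V_A,L^3)$, and a load bound that is a multiple of $\alpha|A|$ and at most $2|A|$. All portals count as terminals. We solve each such instance to within a factor $1+\alpha$ by Theorem~\ref{thm:few}. We keep the choice if its cost is at most $V_As_A$. There are $2^{\tO(1)}$ choices, which we index by $\tO(1)$ bits.

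Each edge of $\gamma_A$ gets one option per choice, with these coordinates.
\begin{itemize}
\item For each color, a flow coordinate. Along $\gamma_A$ these values form a fixed acyclic flow with the chosen supplies.
\item For each bit of the index, a \emph{control} flow coordinate, equal to $V_A$ times that bit. Each class has its own control coordinates, which are zero on all other edges.
\item Cost coordinates for the length of the routing, for the omitted weight, and for $m/n$ times each load bound. Each is spread uniformly over $\gamma_A$.
\end{itemize}
All these values are $O(V_A)$.

\paragraph{Links.} Add a vertex at the center of each dyadic cube that contains a portal or terminal. Join it to its parent, and to the vertices of the same level within distance $O(s/\alpha)$, where $s$ is its side. Join each portal and terminal to the vertex of its smallest cube.

On an edge belonging to $q$, allow every integer flow vector of the colors whose entries are at most $L^2\bud(q)/s$ in absolute value. The length coordinate is the $\ell_1$ norm of the vector.

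A link of length $\ell$ can climb from both ends to cubes of side about $\alpha\ell$, and cross between them. This stretches it by a factor $1+O(\alpha)$, up to a negligible additive term. The bound on the number of links shows that the flows are allowed. The bounds on these edges, integrated over their lengths, total $L^{O(1)}m$.

Finally, for each color add a private path from $b_c$ to $a_c$, whose only option is flow $m_c$ of that color at no cost. Divide all options by $m$, and perturb the vertices slightly so that no three are collinear.

The structured routing defines a selection $F^*$ as required in Theorem~\ref{thm:circ}. Its length is at most $\opt'+O(\alpha m)$, its omitted weight is $O(\alpha m)$, and its load bounds exceed the true loads by $O(\alpha n)$ in total. We guess its $O(1)$ cost integrals to within $1/L$, apply the theorem, and multiply the result by $m$.

\subsection{Checking Consistency}
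The selection $F$ that we obtain may use several choices along one cycle $\gamma_A$. We show that this affects little of it.

Fix a class and a bit. Let $g_A\in\{0,1\}$ be that bit along $\gamma_A$, and let $\bar g_A$ be its mean. Define $f$ on $\gamma_A$, vanishing at one point, by letting $f'$ be $\mathrm{sign}(g_A-\bar g_A)$ minus its mean. Then
\[\int_{\gamma_A}g_Af'=\int_{\gamma_A}|g_A-\bar g_A|.\]
Set $f=0$ outside the boxes of the class. The length of $\gamma_A$ is $\tO(1)$ times its grid spacing, and $\gamma_A$ stays about half a spacing inside its box. So $f$ is $\tO(1)$-Lipschitz, and it extends to $\RR^d$ with the same constant. The guarantee for this control coordinate gives
\[\sum_AV_A\int_{\gamma_A}|g_A-\bar g_A|=\tO(mL^{-\gamma}).\]
Two random points of $\gamma_A$ differ in this bit with probability $\int|g_A-\bar g_A|/|\gamma_A|$. Hence the most frequent choice on $\gamma_A$ is used on all but a length $\sum_{\text{bits}}\int|g_A-\bar g_A|$. Using that choice on the whole cycle, for every $A$, changes $F$ by $o(m)$ in $L^1$.

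Take the routings of the chosen atoms. For each color, consider the integer supplies that are still needed at the portals and terminals. The flow of that color on the link edges meets them, up to a transport of cost $o(m)$. So a minimum cost transport for these supplies costs at most the length of that flow plus $o(m)$. It can be taken integral, and we add it to the routing.

Finally, for each color add both orientations of a tree that joins all portals and terminals. This costs $\tO(m/L)$ and makes the color connected. The result is an $\alpha$-feasible routing of cost $\opt'+O(\alpha m)$. This proves Lemma~\ref{lem:route}, and with it Theorems~\ref{thm:all} and~\ref{thm:main}.

\section{Conclusion}
We gave a PTAS for CVRP with arbitrary capacity in Euclidean spaces of dimension at most seven. The restriction on the dimension comes only from Lemma~\ref{lem:tiles}. At $d=8$, a medium that conducts in exactly four directions gives $\log n$ tiles per box, and our linear program is no longer of polynomial size. Whether there is a PTAS in every fixed dimension remains open. It would also be interesting to derandomize the scheme, and to make the exponent of $n$ independent of $\eps$.

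\end{document}
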